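\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\nn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The asymptotic Plateau problem: the degenerate case]{The asymptotic Plateau problem in hyperbolic space: a universal curvature estimate and the degenerate case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C21; Secondary 35J60, 35J70, 53C42}
\keywords{Asymptotic Plateau problem, degenerate curvature equations, $C^{1,1}$ estimates}

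\begin{abstract}
We study complete hypersurfaces in $\HH^{n+1}$ satisfying $f(\kappa)=\sigma$ with prescribed asymptotic boundary. If the boundary is strictly mean convex or strictly star-shaped, we construct a solution for every concave, symmetric, homogeneous curvature function $f$ and every $\sigma\in[0,1)$. Its Euclidean principal curvatures are bounded by a constant that does not depend on $f$ and stays bounded as $\sigma\to0$. In particular, the degenerate equation $H_k=0$ has a solution of class $C^{1,1}$ up to the boundary. For $\sigma>0$ we obtain smooth solutions with star-shaped boundary in all dimensions, without mean convexity.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. We realize $\HH^{n+1}$ as the half-space $\{x_{n+1}>0\}\subset\RR^{n+1}$ with metric $x_{n+1}^{-2}|dx|^2$, so that $\RR^n=\RR^n\times\{0\}$ lies at infinity. Fix a bounded smooth domain $\Omega\subset\RR^n$. Write $\Gamma=\partial\Omega$, and let $\nn$ be its outer unit normal.

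A properly embedded hypersurface $\Sigma\subset\HH^{n+1}$ \emph{spans} $\Gamma$ if its Euclidean closure is $\Sigma\cup\Gamma$, and $\Sigma\cup\overline\Omega$ bounds a bounded open set $U$ lying on one side of $\Sigma$. Such a hypersurface is complete. We orient it by the Euclidean unit normal $\nu$ pointing out of $U$. Its hyperbolic and Euclidean principal curvatures are denoted by $\kappa_i$ and $\lambda_i$.

Let $K\subsetneq\RR^n$ be an open, convex, symmetric cone containing the positive cone. A \emph{curvature function} is a symmetric, concave function $f\in C(\overline K)$, homogeneous of degree one, such that
\[
f=0\ \text{ on }\partial K,\qquad f(\one)=1,\quad\text{where }\one=(1,\dots,1).
\]
We call $f$ \emph{smooth} if moreover $f\in C^\infty(K)$ and $f_i=\partial f/\partial\kappa_i>0$ in $K$. Smooth examples are $H_k^{1/k}$ and $(H_k/H_l)^{1/(k-l)}$, $l<k$, on the G\aa rding cone $\Gamma_k$, where $H_k$ is the normalized $k$-th elementary symmetric polynomial. A nonsmooth example is the mean of the $p$ smallest entries of $\kappa$, for $p<n$.

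The asymptotic Plateau problem asks for a hypersurface spanning $\Gamma$ with
\begin{equation}\label{eq}
\kappa\in\overline K,\qquad f(\kappa)=\sigma .
\end{equation}
For $\sigma=0$ this is the degenerate equation $\kappa\in\partial K$. Our main result is the following.

\begin{theorem}\label{main}
Suppose that either
\begin{itemize}
\item[(a)] $\Gamma$ has positive mean curvature, or
\item[(b)] $\Omega$ is strictly star-shaped, that is, $\ip x\nn>0$ on $\Gamma$.
\end{itemize}
Let $f$ be any curvature function and let $0\le\sigma\le\bar\sigma<1$. Then $\Gamma$ is spanned by a hypersurface $\Sigma$, a vertical graph in case {\rm(a)} and a radial graph in case {\rm(b)}, with the following properties.
\begin{itemize}
\item[(i)] $\Sigma\cup\Gamma$ is a $C^{1,1}$ hypersurface with boundary, and \eqref{eq} holds almost everywhere.
\item[(ii)] There is $C=C(n,\Omega,\bar\sigma)$, independent of $f$ and $\sigma$, such that
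\begin{equation}\label{est}
|\lambda_i|\le C,\qquad |\kappa_i-\sigma|\le Cx_{n+1}\qquad(1\le i\le n).
\end{equation}
\item[(iii)] If $f$ is smooth and $\sigma>0$, then $\Sigma$ is smooth.
\end{itemize}
In case {\rm(a)}, $\Sigma$ is the only solution among locally $C^{1,1}$ vertical graphs spanning $\Gamma$. If the mean curvature of $\Gamma$ is only nonnegative, then {\rm(i)--(iii)} hold for $\sigma>0$, with $C$ depending also on $\sigma$.
\end{theorem}

The problem goes back to Anderson \cite{An}, who treated minimal varieties. For hypersurfaces this is the case $f=H_1$, $\sigma=0$, and regularity at infinity was studied by Hardt--Lin \cite{HL} and Lin \cite{Lin}. For constant mean curvature, Tonegawa \cite{To} used geometric measure theory, Nelli--Spruck \cite{NS} constructed vertical graphs over mean convex domains, and Guan--Spruck \cite{GS00} constructed radial graphs for star-shaped domains. The Gauss curvature problem was solved by Labourie \cite{La} and Rosenberg--Spruck \cite{RS}. Smooth curvature functions on the positive cone were treated by Guan, Spruck, Szapiel and Xiao \cite{GSS,GSX}.

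For general cones, Guan and Spruck \cite{GS10} proved existence over mean convex domains when $\sigma>\sigma_0\approx0.37$, and Xiao \cite{Xi} lowered this threshold. For $f=H_k^{1/k}$, after work of Lu \cite{Lu} and Wang \cite{W1,W2}, all $\sigma\in(0,1)$ were reached by Mei and Yan \cite{MY}, using a concavity inequality of Yan \cite{Yan}. See also the simultaneous work of Wang \cite{W3}, and Shi--Sui \cite{SS} for $p$-convex hypersurfaces.

The curvature estimates in \cite{GS10,MY,W3} rest on the bound $\nu^{n+1}\ge\sigma$. This bound requires mean convexity, and it gives no control in the limit $\sigma\to0$. One is led to ask:

\medskip
\emph{Do the minimal hypersurfaces of Anderson and the radial graphs of Guan and Spruck have fully nonlinear counterparts with bounded curvature?}
\medskip

Theorem \ref{main} answers this affirmatively. For example, it provides a complete $C^{1,1}$ hypersurface with $H_k=0$ for each $k$. Its last assertion also recovers the existence theorem of \cite{MY}. The estimate uses only $C^{1,1}$ bounds on $\Gamma$, and for boundaries of that class there may be no $C^2$ solution (Remark \ref{sharp}). We do not treat arbitrary boundaries, nor weakly mean convex boundaries at $\sigma=0$.

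The proof separates a gradient estimate, which uses (a) or (b), from a curvature estimate, which holds for every domain. Choose $R,r_0>0$ such that $\Omega$ lies in the ball $\BB_R$ about the origin and has interior and exterior tangent balls of radius $r_0$ at every boundary point. A smooth vector field $Z$ on the open half-space is \emph{tame}, with constant $C_0$, if
\[
|Z|+|DZ|+x_{n+1}|D^2Z|\le C_0\quad\text{in }\BB_{2R}\cap\{x_{n+1}>0\},
\]
all norms being Euclidean. Let $f$ be smooth and $0<\sigma<1$. A \emph{regular solution} is a smooth solution of \eqref{eq} which spans $\Gamma$, has bounded hyperbolic principal curvatures, and satisfies $\inf_\Sigma\ip Z\nu>0$ for some tame field $Z$.

\begin{theorem}\label{curv}
Let $\Omega$ be any bounded smooth domain, and let $\Sigma$ be a regular solution with $0<\sigma\le\bar\sigma<1$. Suppose that $\ip Z\nu\ge1$ on $\Sigma$ for a tame field $Z$ with constant $C_0$. Then \eqref{est} holds with $C=C(n,\bar\sigma,r_0,R,C_0)$.
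\end{theorem}

The key point is to estimate the largest \emph{Euclidean} curvature. Lemma \ref{key} shows that it is a subsolution of the linearized equation, except for one first order term in one direction. This uses only the concavity of $f$. The exceptional term is singular at $\Gamma$. We control it with a weight that depends on the curvature bound being proved, together with a uniform estimate for the normal near $\Gamma$.

Several tools are borrowed. The subtraction of a constant from the angle function is due to Caffarelli--Nirenberg--Spruck \cite{CNS}, and the splitting of indices follows Sheng--Urbas--Wang \cite{SUW}. Lemma \ref{normal} is a gradient estimate in the spirit of Korevaar \cite{Ko}. The spherical barriers and the quantity $(\nu^{n+1}-\sigma)/x_{n+1}$ come from \cite{GSS,GS10}.

\section{Preliminaries}

In this section $f$ is smooth, $0<\sigma\le\bar\sigma$, and $\Sigma$ is a regular solution.

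\subsection{Notation and conventions}

Unless stated otherwise, metrics and derivatives are Euclidean. Let $E=E_{n+1}$ be the vertical unit vector, and set
\[
s=\sqrt{1-\sigma^2},\qquad u=x_{n+1}|_\Sigma,\qquad \vartheta=\ip\nu E,\qquad \beta=\frac{\vartheta-\sigma}{u}.
\]
Let $h$ be the second fundamental form of $\Sigma$. At a given point we use an orthonormal frame $e_i$ with $h_{ij}=\lambda_i\delta_{ij}$ and $\lambda_1\ge\dots\ge\lambda_n$. Then
\[
x_{ij}=h_{ij}\nu,\qquad \nu_i=-\lambda_ie_i,\qquad \vartheta_i=-\lambda_iu_i,\qquad \nabla u=E-\vartheta\nu,\qquad \kappa_i=u\lambda_i+\vartheta .
\]
The tensor $h_{ij;k}$ is totally symmetric, and
\begin{equation}\label{comm}
h_{11;ii}=h_{ii;11}+\lambda_1^2\lambda_i-\lambda_1\lambda_i^2 .
\end{equation}

Let $\mathcal A$ be the second fundamental form of $\Gamma$ in $\RR^n$, positive for a ball, and put $\mathcal H=\operatorname{tr}\mathcal A/(n-1)$. The two-sided ball condition makes $\nn$ Lipschitz on $\Gamma$ with constant $1/r_0$. Extend $\nn$ to a bounded Lipschitz map $\RR^n\to\RR^n$, and let $X(\cdot,x_{n+1})$ be the mollification of this extension at scale $x_{n+1}$. Then $X$ is horizontal and tame, with constant depending on $n$ and $r_0$, and it has boundary values $\nn$ on $\Gamma$. We put
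\[
N=sX+\sigma E .
\]

\subsection{The curvature function and the linearized operator}

Every curvature function is superadditive, positive in $K$, nondecreasing in each variable, and satisfies $f\le H_1$. In the smooth case, concavity and symmetry give
\[
f_1\le\dots\le f_n,\qquad S:=\sum_if_i\ge1 .
\]
Write $F(W)$ for $f$ evaluated at the eigenvalues of a symmetric matrix $W$. Suppose that $W$ is diagonal with decreasing entries $\mu_i$, and that $\mu_1$ has multiplicity $m$. By \cite[Theorem 5.1]{And}, for every symmetric matrix $\eta$,
\begin{equation}\label{conc}
-D^2F(W)(\eta,\eta)\ge2\sum_{i>m}\frac{f_i-f_1}{\mu_1-\mu_i}\,\eta_{1i}^2 .
\end{equation}

On $\Sigma$ define $Q=\sum_i f_i\lambda_i^2$ and $B=-\sum_i f_i\lambda_i$. Euler's identity $\sum_i f_i\kappa_i=\sigma$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{B}
B=\frac{S\vartheta-\sigma}{u}=S\beta+(S-1)\frac\sigma u,\qquad |B|\le\min\Big\{\frac{2S}{u},\sqrt{SQ}\Big\}.
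\end{equation}
We use the operators
\[
L\xi=\sum_if_i\xi_{ii}-\frac Su\ip{\nabla u}{\nabla\xi},\qquad J=L+P,\qquad P=Q-\frac{B\vartheta}{u}.
\]
Under a normal variation $\xi\nu$, the shape operator, $u$ and $\vartheta$ vary by $\nabla^2\xi+\xi h^2$, $\xi\vartheta$ and $-\ip{\nabla u}{\nabla\xi}$, respectively. Hence $f(\kappa)$ varies by $uJ\xi$.

\subsection{Formulas on solutions}

\begin{lemma}\label{formulas}
On $\Sigma$,
\begin{equation}\label{Lx}
Lx=\frac{\sigma\nu-SE}{u},\qquad J\nu=-\frac BuE,\qquad J\ip x\nu=0 .
\end{equation}
In particular, $|Lx|\le2S/u$ and $Lu\le-(1-\bar\sigma)S/u$. For a tame field $Y$,
\begin{equation}\label{JY}
\Big|J\ip Y\nu+\frac BuY^{n+1}\Big|\le C\Big(\frac Su+\sqrt{SQ}\Big),
\end{equation}
where $C$ depends only on $n$ and the constant of $Y$.
\end{lemma}

\begin{proof}
We have $Lx=-B\nu-\frac Su(E-\vartheta\nu)$, which is the first identity. Differentiating the equation once gives
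\begin{equation}\label{once}
\sum_if_ih_{ii;j}=\frac{u_j}{u}(S\lambda_j+B).
\end{equation}
Since $\nu_{ii}=-\sum_jh_{ii;j}e_j-\lambda_i^2\nu$, we obtain $L\nu=-\frac Bu\nabla u-Q\nu$, which is the second identity. The product rule now gives
\[
J\ip Y\nu=-\frac BuY^{n+1}+\sum_if_i\ip{D^2Y(e_i,e_i)}\nu+\ip{DY(Lx)}\nu-2\sum_if_i\lambda_i\ip{DY(e_i)}{e_i}.
\]
This implies \eqref{JY}. For $Y=x$ the right side equals $-B-B+2B=0$. (The inclusion $\Sigma\subset\overline\BB_R$ is proved in Lemma \ref{barrier}.)
\end{proof}

\begin{lemma}\label{key}
Let $\psi$ be smooth near $p\in\Sigma$, with $\psi\ge\lambda_1$ and $\psi(p)=\lambda_1(p)$. Let $m$ be the multiplicity of $\lambda_1(p)$. Then, at $p$,
\begin{equation}\label{keyineq}
J\psi\ge\frac\sigma u\lambda_1^2-4f_1\frac{u_1}{u}\psi_1+2\sum_{i>m}\frac{f_i\psi_i^2}{\lambda_1-\lambda_i}.
\end{equation}
\end{lemma}

\begin{proof}
By \cite[Lemma 5]{BCD}, applied to $-h$,
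\begin{equation}\label{bcd}
h_{kl;i}=\psi_i\delta_{kl}\quad(k,l\le m),\qquad
\psi_{ii}\ge h_{11;ii}+2\sum_{l>m}\frac{h_{1l;i}^2}{\lambda_1-\lambda_l}.
\end{equation}
Put $t=u_1/u$ and $T=S\lambda_1+B=\sum_if_i(\lambda_1-\lambda_i)$. We compute
\[
(u^{-1})_{11}=\frac{2t^2}{u}-\frac{\vartheta\lambda_1}{u^2},\qquad
\Big(\frac\vartheta u\Big)_{11}=-\frac1u\sum_ju_jh_{11;j}-\frac\vartheta u\lambda_1^2+2t^2\lambda_1+\vartheta(u^{-1})_{11}.
\]
Write the equation as $F(h+\vartheta u^{-1}I)=\sigma/u$ and differentiate twice in the direction $e_1$. By \eqref{conc} and $h_{11;j}=\psi_j$,
\[
\sum_if_ih_{ii;11}\ge\frac Su\ip{\nabla u}{\nabla\psi}+\frac{S\vartheta}u\lambda_1^2+\frac{B\vartheta}u\lambda_1-2t^2T+2\sum_{i>m}\frac{f_i-f_1}{\lambda_1-\lambda_i}\psi_i^2 .
\]
By \eqref{comm}, passing to $\sum_i f_ih_{11;ii}$ adds $-B\lambda_1^2-Q\lambda_1$. Multiply the inequality in \eqref{bcd} by $f_i$, sum over $i$, and keep from the double sum only the terms with $i=1$ or $i=l$. Since $S\vartheta/u-B=\sigma/u$, the result is
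\begin{equation}\label{almost}
J\psi\ge\frac\sigma u\lambda_1^2-2t^2T+2\sum_{i>m}\frac{f_ih_{ii;1}^2}{\lambda_1-\lambda_i}+2\sum_{i>m}\frac{f_i\psi_i^2}{\lambda_1-\lambda_i}.
\end{equation}

For $1<i\le m$ we have $h_{ii;1}=h_{1i;i}=0$. Thus \eqref{once} gives $\sum_{i>m}f_ih_{ii;1}=tT-f_1\psi_1$. Using $a^2/d\ge2ta-t^2d$ for $d>0$, we find
\[
2\sum_{i>m}\frac{f_ih_{ii;1}^2}{\lambda_1-\lambda_i}\ge4t(tT-f_1\psi_1)-2t^2T=2t^2T-4tf_1\psi_1 .
\]
The terms $2t^2T$ cancel in \eqref{almost}, and \eqref{keyineq} follows.
\end{proof}

\subsection{Behavior at infinity}

\begin{lemma}\label{barrier}
We have $\Sigma\subset\overline\BB_R$, and $\operatorname{dist}(x,\Gamma)\le C(\bar\sigma)u(x)$ on $\Sigma$. Moreover,
\begin{equation}\label{C0}
|\ip{x-x_0}{N(x_0)}|\le\frac{|x-x_0|^2}{2r_0}\qquad(x\in\Sigma,\ x_0\in\Gamma).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta\subset\RR^n$ be an open ball with center $a$ and radius $r$. Let $\Delta^\pm$ be the intersection of the half-space with the open ball of radius $r/s$ centered at $a\pm(\sigma r/s)E$. The hyperbolic curvatures of $\partial\Delta^-$ for the outer normal, and of $\partial\Delta^+$ for the inner normal, all equal $\sigma$.

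If $\Delta\subset\Omega$, then $\Delta^-\subset U$. Indeed, replace $\sigma$ by some $\sigma'>\sigma$ in the construction, and let the radius grow from zero while staying below $r$. A first contact with $\Sigma$ would give $\kappa_i\ge\sigma'$ for all $i$, contradicting $f(\kappa)=\sigma$. Now let $\sigma'\to\sigma$. The same argument with $\sigma'<\sigma$ shows that $\Delta^+\cap U=\emptyset$ if $\Delta\cap\Omega=\emptyset$. Shrinking large hemispheres, which have $\kappa=0$, gives $\Sigma\subset\overline\BB_R$.

For the distance bound, take $a$ to be the horizontal projection of $x$ and $r=\operatorname{dist}(a,\Gamma)$. For \eqref{C0}, use the two tangent balls at $x_0$. They show that $\Sigma$ misses the open balls of radius $r_0/s$ centered at $x_0\pm(r_0/s)N(x_0)$.
\end{proof}

Let $Z$ be a tame field with $\inf\ip Z\nu>0$. In a ball of fixed small radius about any point of $\overline\Sigma$, segments in the half-space with direction close to $Z$ can cross $\Sigma$ only by leaving $U$. So each crosses at most once. Thus $\Sigma$ is a single uniformly Lipschitz graph near each of its points.

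The vector $\kappa$ stays in a compact subset of $K$, so the equation is uniformly elliptic on $\Sigma$. The Evans--Krylov and Schauder estimates then bound all derivatives of these local graphs after rescaling by $1/u$. These bounds depend on the particular solution, but the limits in the next lemma do not.

\begin{lemma}\label{limits}
As $p\in\Sigma$ tends to $x_0\in\Gamma$,
\[
\nu(p)\to N(x_0),\qquad \beta(p)\to s\mathcal H(x_0),\qquad \limsup|\lambda_i(p)|\le1/r_0 .
\]
\end{lemma}

\begin{proof}
Let $p_j\to x_0$, put $\rho_j=u(p_j)$, and let $x_j\in\Gamma$ be nearest to $p_j$. Use orthonormal coordinates
\[
x=x_j+y+t\tau+wN(x_j),\qquad y\in T_{x_j}\Gamma,\quad \tau=-\sigma\nn(x_j)+sE .
\]
By Lemma \ref{barrier} and the preceding bounds, $(\Sigma-x_j)/\rho_j$ converges smoothly, with multiplicity one, to the half-plane $\{w=0,\ t>0\}$. The two barrier balls determine the orientation, so $\nu(p_j)\to N(x_0)$. On compact sets the rescaled hypersurfaces are graphs $w=\rho_jv_j(y,t)$, and $v_j$ is locally bounded by \eqref{C0}.

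The half-plane solves \eqref{eq}, and $f_i(\sigma\one)=1/n$. Linearizing there, we see that $v_j$ satisfies a linear equation whose coefficients converge smoothly to those of
\begin{equation}\label{model}
t\Delta v-nv_t=0 .
\end{equation}
A subsequence therefore converges in $C^2_{\rm loc}$ to a solution $v$ of \eqref{model}.

The point $x'\in\Gamma$ near $x_j$ with tangential coordinate $y$ satisfies
\[
x'=x_j+y-\tfrac12\mathcal A(y,y)\nn(x_j)+O(|y|^3),\qquad N(x')=N(x_j)+s\mathcal Ay+O(|y|^2).
\]
Applying \eqref{C0} at $x'$ and passing to the limit gives $|v+\frac s2\mathcal A(y,y)|\le t^2/(2r_0)$.

The function $v_0=-\frac s2\big(\mathcal A(y,y)+\mathcal Ht^2\big)$ solves \eqref{model}, and $(v-v_0)/t^2$ is bounded. Suppose that its supremum $a$ is positive. Translating in $y$, rescaling and taking a limit, we obtain a solution of \eqref{model} touching $at^2$ from below at $(0,1)$. This is impossible, since $(t\Delta-n\partial_t)t^2=2(1-n)t<0$. The infimum is treated in the same way, so $v=v_0$. Consequently
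\[
h(p_j)\to D^2v_0=-s\operatorname{diag}(\mathcal A,\mathcal H),\qquad \beta(p_j)\to-\partial_tv_0/t=s\mathcal H. \qedhere
\]
\end{proof}

\section{Proofs of Theorem \ref{curv} and Theorem \ref{main}}

\subsection{The curvature estimate}

Assume the hypotheses of Theorem \ref{curv}. Here $C$ and $c$ denote positive constants depending only on $n,\bar\sigma,r_0,R,C_0$. By Lemma \ref{limits},
\[
M:=\max\Big\{1,\sup_\Sigma\lambda_1\Big\}<\infty .
\]

\begin{lemma}\label{normal}
On $\Sigma$ we have
\begin{equation}\label{nuN}
|\nu-N|\le C\min\{\sqrt u,\sqrt M\,u\},\qquad |\beta|\le C\min\{u^{-1/2},\sqrt M\}.
\end{equation}
\end{lemma}

\begin{proof}
The second bound is the vertical component of the first. It suffices to consider $p\in\Sigma$ for which $\rho=u(p)/2$ is small. Let $x_0\in\Gamma$ be nearest to $p$, and put
\[
N_0=N(x_0),\quad Z_0=Z(x_0),\quad z=\ip{x-x_0}{N_0},\quad \varphi=\ip{Z_0}\nu,\quad \omega=|\nu-N_0| .
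\]
On the compact set $\Sigma\cap\overline\BB_\rho(p)$ we have
\[
\rho\le u\le3\rho,\qquad |z|\le C_1\rho^2,\qquad |N-N_0|\le C\rho,\qquad \tfrac12\le\varphi\le C .
\]
Lemma \ref{limits} gives $\ip{Z_0}{N_0}\ge1$.

Let $G=(1-\ip{N_0}\nu)/\varphi=\omega^2/(2\varphi)$. By \eqref{Lx} and \eqref{B},
\[
\varphi LG+2\sum_if_i\varphi_iG_i=J(1-\ip{N_0}\nu)-GJ\varphi\ge Q-CS\rho^{-2}.
\]
Since $|\varphi_i|\le C|\lambda_i|$, it follows that $LG\ge cQ-CS\rho^{-2}-C_2\sum_i f_iG_i^2$. Hence $\Psi=e^{C_2G}-1$ satisfies
\begin{equation}\label{Psi}
L\Psi\ge cQ-CS\rho^{-2},\qquad c\omega^2\le\Psi\le C\omega^2 .
\end{equation}
Moreover, $\nabla\Psi=\mu\,hV$, where $c\le\mu\le C$ and $V=N_0+GZ_0-\nu$ is the tangential part of $N_0+GZ_0$. This vector satisfies
\begin{equation}\label{V}
|V|\le C\omega,\qquad \ip V{\nabla z}=\ip V{N_0}\ge\tfrac12\omega^2 .
\end{equation}

Fix $C_3\ge1+\sup\Psi$ and consider, for a large constant $\Lambda$,
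\[
\Phi=\Psi+\frac{\Lambda z}{\rho}-C_3\frac{|x-p|^2}{\rho^2}.
\]
If $2\Lambda C_1\rho<1$, then $\Phi$ attains its maximum at an interior point $q$, and
\begin{equation}\label{pq}
\Psi(p)+C_3\frac{|q-p|^2}{\rho^2}\le\Psi(q)+2C_1\Lambda\rho .
\end{equation}

Suppose that $\Psi(q)\ge\Lambda\rho$. Then $|q-p|\le C\rho\,\omega(q)$, with $C$ independent of $\Lambda$. Pairing $\nabla\Phi(q)=0$ with $V$ and using \eqref{V}, we obtain
\[
\mu\,h(V,V)\le-(\Lambda/2-C)\,\omega^2/\rho .
\]
For large $\Lambda$ this gives $\lambda_n\le-c\Lambda/\rho$. Since $f_n\ge S/n$, we have $Q\ge c\Lambda^2S\rho^{-2}$. By \eqref{Psi} and $|Lx|\le2S/u$,
\[
0\ge L\Phi(q)\ge(c\Lambda^2-C\Lambda-C)S\rho^{-2}.
\]
Fix $\Lambda$ so large that this is false. Then $\Psi(q)<\Lambda\rho$, and \eqref{pq} gives $\omega(p)\le C\sqrt\rho$. This proves $|\nu-N|\le C\sqrt u$.

In particular, $\ip{N_0}\nu\ge0$ on $\Sigma\cap\overline\BB_\rho(p)$ when $\rho$ is small. Along a unit speed geodesic of $\Sigma$ in this ball, we therefore have $z''=h(\dot\gamma,\dot\gamma)\ip{N_0}\nu\le M$. Following the geodesic from $p$ in the direction $-\nabla z$ for the length $\ell=\rho/\sqrt M$, we find
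\[
|\nabla z(p)|\le\frac{2C_1\rho^2}{\ell}+\frac{M\ell}{2}\le C\sqrt M\rho .
\]
As $\omega(p)\le\sqrt2\,|\nabla z(p)|$, the proof is complete.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{curv}}]
We may assume that $M\ge16$. By Lemma \ref{normal}, there is a controlled $\delta>0$ such that $\ip N\nu\ge3/4$ for $u\le\delta$. Choose a cutoff $\chi(x_{n+1})$ with values in $[0,1]$, equal to $1$ below $\delta/2$ and to $0$ above $\delta$. Define
\[
Y=\chi N+(1-\chi)Z+M^{-1/2}E,\qquad \varphi=\ip Y\nu-\tfrac14 .
\]
The field $Y$ is tame with constant $C$, and $1/4\le\varphi\le C$. By \eqref{nuN},
\begin{equation}\label{Ytan}
\big|\ip Y{e_i}-M^{-1/2}u_i\big|\le C\sqrt M\,u\quad\text{on }\Sigma .
\end{equation}

\medskip\noindent\textbf{Step 1: an inequality for the weight.} We claim that
\begin{equation}\label{Jphi}
J\varphi\le-\frac Q8+C\frac Su+C\frac{\sigma\sqrt M}{u}.
\end{equation}
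By \eqref{JY},
\[
J\varphi\le-\frac Q4-\frac Bu\Big(Y^{n+1}-\frac\vartheta4\Big)+C\Big(\frac Su+\sqrt{SQ}\Big).
\]
Where $u\ge\delta/2$, the middle term is at most $CS/u$. Where $u\le\delta/2$, it equals
\[
-\frac34\,\frac{\sigma B}{u}-\frac{B}{\sqrt M\,u}+\frac{B\beta}{4}.
\]
We estimate these three terms by \eqref{B} and \eqref{nuN}:
\begin{gather*}
\frac{\sigma B}u=\frac{\sigma\beta}u+(S-1)\frac\sigma u\Big(\beta+\frac\sigma u\Big)\ge\frac{\sigma\beta}{u}-\frac{S\beta^2}{4}\ge-C\frac{\sigma\sqrt M}u-C\frac Su,\\
\frac B{\sqrt M\,u}\ge\frac{S\beta}{\sqrt M\,u}\ge-C\frac Su,\qquad\qquad |B\beta|\le C\sqrt{\frac{SQ}{u}} .
\end{gather*}
Since $u\le R$, Young's inequality gives \eqref{Jphi}.

\medskip\noindent\textbf{Step 2: the maximum principle.} Let $A\ge1$ be a constant to be chosen, and put
\[
M_0=\sup_\Sigma\frac{\lambda_1}{\varphi e^{Au}} .
\]
Constants that depend also on $A$ carry the subscript $A$. We have $M_0\ge c_AM$, while near $\Gamma$ the quotient has upper limit at most $4/r_0$. Thus, if $M$ is large, the supremum is attained at some $p\in\Sigma$, and $\lambda_1(p)\ge c_AM$.

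Set $\psi=M_0\varphi e^{Au}$ and $\zeta_i=\psi_i/\psi=\varphi_i/\varphi+Au_i$. Then
\[
\frac{J\psi}{\psi}=\frac{J\varphi}\varphi+ALu+\sum_if_i\Big(\zeta_i^2-\frac{\varphi_i^2}{\varphi^2}\Big).
\]
Apply Lemma \ref{key} at $p$, and let $\mathcal I=\{i:|\lambda_i|\ge\lambda_1\}$. If $i\notin\mathcal I$, then $i>m$ and $2\lambda_1/(\lambda_1-\lambda_i)\ge1$. So the last sum in \eqref{keyineq}, divided by $\lambda_1$, absorbs $f_i\zeta_i^2$. If $i\in\mathcal I$ and $M$ is large, then
\[
\zeta_i^2-\frac{\varphi_i^2}{\varphi^2}=2Au_i\frac{\varphi_i}\varphi+A^2u_i^2\le C_A|\lambda_i| .
\]
It follows that
\begin{equation}\label{mp}
\frac{\sigma\lambda_1}u\le\frac{J\varphi}\varphi-A(1-\bar\sigma)\frac Su+4f_1\frac{u_1}u\zeta_1+C_A\sum_{i\in\mathcal I}f_i|\lambda_i| .
\end{equation}

It remains to treat the term containing $\zeta_1$. Since $\varphi_1=-\lambda_1\ip Y{e_1}+\ip{DY(e_1)}\nu$, estimate \eqref{Ytan} gives
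\[
4f_1\frac{u_1}u\zeta_1\le4f_1\frac{u_1^2}{u}\Big(A-\frac{\lambda_1}{\sqrt M\,\varphi}\Big)+C\sqrt Mf_1\lambda_1+C\frac Su .
\]
For large $M$ the first term on the right is nonpositive, because $\lambda_1\ge c_AM$. Insert this and \eqref{Jphi} into \eqref{mp}, and use $\lambda_1\sum_{i\in\mathcal I}f_i|\lambda_i|\le Q$. We arrive at
\[
\frac\sigma u\big(\lambda_1-C\sqrt M\big)+\big(A(1-\bar\sigma)-C\big)\frac Su+\Big(c-\frac{C\sqrt M+C_A}{\lambda_1}\Big)Q\le0 .
\]
Fix $A$ so that the second term is positive. For large $M$ the other two terms are nonnegative, a contradiction. Hence $M\le C$.

Now \eqref{nuN} gives $|\beta|\le C$. Since $H_1(\kappa)\ge f(\kappa)=\sigma$, we have $\sum_i\lambda_i\ge-n\beta$, and so $|\lambda_i|\le C$. Finally, $\kappa_i-\sigma=u(\lambda_i+\beta)$.
\end{proof}

\subsection{Transversality}

\begin{proposition}\label{trans}
Let $\Sigma$ be a regular solution with $\sigma\le\bar\sigma$.
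\begin{itemize}
\item[(a)] Suppose that $\mathcal H\ge0$ and $\inf\vartheta>0$. Then
\begin{equation}\label{theta}
\vartheta\ge\sigma+su\min_\Gamma\mathcal H .
\end{equation}
If $\min\mathcal H>0$, then $\ip{X+AE}\nu\ge s$ for some $A=A(n,\bar\sigma,r_0,R,\min\mathcal H)$.
\item[(b)] Suppose that $\theta:=\min_\Gamma\ip x\nn>0$ and $\inf\ip x\nu>0$. Then
\[
\ip{x+\tfrac\theta2E}\nu\ge\tfrac\theta2,\qquad \ip x\nu\ge c(n,\bar\sigma,r_0,R,\theta)>0 .
\]
\end{itemize}
\end{proposition}

\begin{proof}
(a) Substituting $\vartheta=\sigma+u\beta$ into $J\vartheta=-B/u$, and using \eqref{Lx} and \eqref{B}, we get
\[
u^3\Big(L\beta+\frac2u\sum_if_iu_i\beta_i\Big)=-\vartheta u^2\Big(Q-\frac{B^2}S\Big)-\sigma(S-1)\Big(1-\frac{\sigma\vartheta}S\Big)\le0 .
\]
The minimum principle and Lemma \ref{limits} prove \eqref{theta}. In particular, $B\ge Ss\min\mathcal H\ge0$.

Suppose that $\min\mathcal H>0$, and let $\xi=s-\ip{X+AE}\nu$. By \eqref{JY},
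\[
J\xi\ge sQ+(A-1)\frac Bu-C\Big(\frac Su+\sqrt{SQ}\Big)\ge(A-1)\frac Bu-C\frac Su>0
\]
for large $A$. At $\Gamma$ we have $\xi\to-A\sigma<0$. If $\xi$ were positive somewhere, $\xi/\vartheta$ would have a positive interior maximum $a$. There $J(\xi-a\vartheta)\le0$, whereas $J(\xi-a\vartheta)=J\xi+aB/u>0$. Thus $\xi\le0$.

(b) Put $\varphi=\ip x\nu$, and let $\nu'$ be the horizontal part of $\nu$. For a horizontal unit vector $e$, both $\ip e\nu$ and $\varphi$ lie in the kernel of $J$. Their quotient obeys the maximum principle, and its boundary values are at most $1/\theta$. Hence
\begin{equation}\label{horiz}
\varphi\ge\theta|\nu'| .
\end{equation}

The set $\{\vartheta\le0\}$ is compact, by Lemma \ref{limits}. On it $B<0$, and so
\[
P\ge\frac{B^2}S-\frac{B\vartheta}u=-\frac{\sigma B}{Su}>0,\qquad L\varphi=-P\varphi<0 .
\]
The minimum of $\varphi$ over this set is therefore attained where $\vartheta=0$, and there $\varphi\ge\theta$ by \eqref{horiz}. Thus $\varphi+\frac\theta2\vartheta\ge\frac\theta2$ where $\vartheta\le0$. Where $\vartheta\ge0$, the same bound follows from \eqref{horiz} and $|\nu'|+\vartheta\ge1$.

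Theorem \ref{curv} now applies, and its proof gives $|\vartheta-\sigma|\le Cu$. It follows that $|\nu'|+u|\vartheta|\ge c$. On the other hand, $u|\vartheta|\le\varphi+R|\nu'|$. Together with \eqref{horiz}, this gives $\varphi\ge c$.
\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
We may assume that $\bar\sigma\ge1/2$. Put $Z_*=E$ in the mean convex cases and $Z_*=x$ in the star-shaped case. Call a regular solution \emph{graphical} if $\inf\ip{Z_*}\nu>0$. The flow lines of $Z_*$ can only leave $U$, so such a solution is a vertical or a radial graph, respectively.

By Proposition \ref{trans} and Theorem \ref{curv}, all graphical solutions satisfy \eqref{est}, with the asserted dependence of $C$. In the weakly mean convex case, take $Z=E/\sigma$.

These bounds give compactness up to the boundary. Away from $\Gamma$, transversality represents the solutions as single graphs of controlled size, with bounded first and second derivatives. Near $x_0\in\Gamma$, \eqref{nuN} gives $\ip{\nn(x_0)}\nu\ge s/2$. Short horizontal segments parallel to $\nn(x_0)$, running from one barrier ball of Lemma \ref{barrier} to the other, therefore meet $\Sigma$ exactly once. So $\Sigma$ is a graph over a half-disc of controlled radius, again with bounded first and second derivatives. Every sequence of graphical solutions thus has a subsequence converging in $C^1$, up to $\Gamma$, to a $C^{1,1}$ hypersurface spanning $\Gamma$. The limit satisfies \eqref{est} and inherits the bounds of Proposition \ref{trans}.

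\medskip\noindent\textbf{Step 1: smooth $f$ and $\sigma>0$.} We use the deformation of Li and Li \cite{LL}. For $0\le t\le1$, put
\[
f^t(\kappa)=f\big(t\kappa+(1-t)H_1(\kappa)\one\big),\qquad \sigma_t=\frac{1-t}2+t\sigma .
\]
Each $f^t$ is a smooth curvature function on the corresponding preimage of $K$, and $f^0=H_1$. Let $\mathcal T$ be the set of $t$ for which $f^t(\kappa)=\sigma_t$ has a graphical solution.

Two known results show that $0\in\mathcal T$. If $\mathcal H\ge0$, the equation $H_1=1/2$ has a smooth solution spanning $\Gamma$ which is a vertical graph, with bounded hyperbolic curvatures and $\vartheta\ge1/2$ \cite{GS10}. If $\Omega$ is strictly star-shaped, it has a smooth solution spanning $\Gamma$ which is the radial graph of a function of class $C^{1,1}$ on the closed upper hemisphere \cite{GS00}.

The set $\mathcal T$ is closed. Indeed, by \eqref{est}, the vectors $t\kappa+(1-t)H_1\one$ stay in a fixed compact subset of $K$. The Evans--Krylov and Schauder estimates make the above convergence locally smooth. The limit is graphical by Proposition \ref{trans}, since $\sigma_t\ge\min\{\sigma,1/2\}$.

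To prove that $\mathcal T$ is open, let $\Sigma$ be a graphical solution at parameter $t$. Its induced hyperbolic metric has bounded geometry. Consider the hypersurfaces $\{x+uw\nu\}$, with $w$ small in the uniform H\"older space $C^{2,\alpha}(\Sigma)$ of this metric. By the local graph property, they are embedded, span $\Gamma$, and satisfy $\inf\ip{Z_*}\nu>0$. The linearized operator is
\[
\mathcal Mw=uJ(uw).
\]
It is uniformly elliptic with bounded coefficients for the hyperbolic metric. We show that $\mathcal M:C^{2,\alpha}\to C^\alpha$ is an isomorphism.

The function $\phi=\ip{Z_*}\nu/u$ is positive and tends to infinity at $\Gamma$. By \eqref{Lx}, and \eqref{theta} in the mean convex cases, $\mathcal M\phi\le0$. The maximum principle for $w/\phi$ shows that every bounded solution of $\mathcal Mw=0$ vanishes. It also shows that the Dirichlet problem is uniquely solvable on each member of a smooth compact exhaustion of $\Sigma$. Moreover, by Lemma \ref{limits},
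\[
\mathcal M1=\sigma_t\vartheta-S+u^2P\longrightarrow\sigma_t^2-1<0\quad\text{at }\Gamma .
\]

We claim that $\sup|w|\le C\sup|\mathcal Mw|$ for zero boundary values, uniformly over the exhaustion. Otherwise there are $w_j$ with $\max|w_j|=\max w_j=1$ and $\sup|\mathcal Mw_j|\to0$. At a maximum point we have $\mathcal Mw_j\le\mathcal M1$, so these points remain in a compact set. A subsequence then converges to a nonzero bounded solution of $\mathcal Mw=0$, which is impossible. The claim and the Schauder estimates give surjectivity.

By the implicit function theorem, $\mathcal T$ is open. Hence $1\in\mathcal T$.

\medskip\noindent\textbf{Step 2: arbitrary $f$ and $\sigma\ge0$.} Extend $f$ by $-\infty$ outside $\overline K$. It is then the infimum of its linear majorants, and these have nonnegative coefficients. Adding small multiples of $H_1$, we may use only majorants with positive coefficients. Choose increasing, finite, permutation invariant sets $\mathcal F_j$ of such majorants, containing $H_1$, so that $g_j=\min_{\ell\in\mathcal F_j}\ell$ decreases pointwise to $f$. Note that $g_j(\one)=1$. On the cone $\{g_j>0\}$ define
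\[
f^{(j)}=c_j\Big(\sum_{\ell\in\mathcal F_j}\ell^{-q_j}\Big)^{-1/q_j},
\]
where $c_j$ is fixed by $f^{(j)}(\one)=1$. These are smooth curvature functions. If $q_j$ grows fast enough, then $f^{(j)}/g_j\to1$ uniformly.

Take $\sigma_j=\sigma$ if $\sigma>0$, and $\sigma_j\downarrow0$ otherwise. Step 1 provides graphical solutions $\Sigma_j$ of $f^{(j)}(\kappa)=\sigma_j$. A subsequence converges to a hypersurface $\Sigma$ with the stated regularity, graph property and bounds. It remains to check the equation.

Let $\mu$ be a limit of curvature vectors $\kappa^j$ of $\Sigma_j$. Then $g_j(\kappa^j)\to\sigma$. Hence $g_i(\mu)\ge\sigma$ for each fixed $i$, so $\mu\in\overline K$ and $f(\mu)\ge\sigma$. If $f(\mu)>\sigma$, then $\mu\in K$ and $g_j(\kappa^j)\ge f(\kappa^j)\to f(\mu)$, a contradiction. Thus $\mu$ satisfies \eqref{eq}.

Now take a point where a local graph function of $\Sigma$ is twice differentiable. Perturb its second order Taylor polynomial by $\pm\varepsilon$ times the squared distance to the point. Vertical translates of these polynomials touch the graph functions of $\Sigma_j$ from above and from below at nearby points. Letting $j\to\infty$ and then $\varepsilon\to0$, we obtain ordered vectors $\mu^-\le\kappa\le\mu^+$, where both $\mu^\pm$ satisfy \eqref{eq}. By monotonicity, so does $\kappa$. This proves (i) and (ii), and (iii) was proved in Step 1.

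\medskip\noindent\textbf{Step 3: uniqueness in case (a).} By \eqref{theta}, our solution has $\vartheta>\sigma$. Suppose that there is a second solution. Label the two graph functions $v,w$ so that $w-v$ has a positive maximum in $\Omega$. At a maximum point their gradients agree, so both graphs have the same value $\vartheta>\sigma$ there.

Jensen's lemma \cite[Lemma A.3]{CIL} provides limits $h_w\le h_v$ of their Euclidean shape operators, taken along points where both equations hold. Therefore $F(vh_v+\vartheta I)=F(wh_w+\vartheta I)=\sigma$, and
\[
vh_v+\vartheta I\ge\frac vw\,(wh_w+\vartheta I)+\Big(1-\frac vw\Big)\vartheta I .
\]
Monotonicity and concavity yield $\sigma\ge\frac vw\sigma+(1-\frac vw)\vartheta>\sigma$, a contradiction.
\end{proof}

\begin{remark}\label{sharp}
In case (b), the constant $C$ depends only on $n,\bar\sigma,r_0,R,\theta$. Smoothing the radial function of $\Omega$ therefore extends the existence statement and \eqref{est} to strictly star-shaped domains of class $C^{1,1}$. In this class the regularity cannot be improved.

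Let $\Omega$ be the unit neighborhood of a segment $I\subset\RR^n$ centered at the origin. Take $K=\Gamma_k$ with $k\ge2$, and $\sigma=0$. The upper half $\Sigma_0$ of $\{\operatorname{dist}(\cdot,I)=1\}\subset\RR^{n+1}$ has $\kappa=0$ on its spherical parts and $\kappa=(u,0,\dots,0)$ on its cylindrical part. It solves \eqref{eq}, but it is not $C^2$.

Any $C^2$ solution $\Sigma$ spanning $\Gamma$ would equal $\Sigma_0$. Indeed, the interior barriers of Lemma \ref{barrier} show that $U$ contains the region under $\Sigma_0$. For the reverse inclusion, fix $t>0$ and shrink the $\rho$-neighborhood of $I+tE$ from large $\rho$ down to $\rho=\sqrt{1+t^2}$. An earlier contact with $\Sigma$ would make $n-1$ of the $\kappa_i$ at most $-t/\rho$. This is impossible, because any $n-1$ entries of a vector in $\overline\Gamma_2$ have nonnegative sum. Let $t\to0$. Thus no $C^2$ solution exists for this boundary.
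\end{remark}

\end{document}
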